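\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Uapp}{U^{\rm app}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Inviscid limit and boundary layers for the strongly stratified Boussinesq system with a no-slip wall and large ill-prepared initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Boussinesq system above a no-slip wall, when the Froude number $\ee$ and the isotropic viscosity $\nu$ both go to zero. In the regime $\ee\leq A\nu$, with $A$ arbitrary, we justify a boundary layer expansion on any bounded time interval, for Sobolev perturbations and in the presence of large internal waves. No smallness, monotonicity or analyticity is required of the layer. Without stratification such an expansion is known to fail. When $\ee=o(\nu^{7/4})$ we also obtain the inviscid limit for all Leray solutions, for any oscillating part of finite energy and with no vertical regularity of the limit flow. The main difficulty is the product of the vertical velocity with a shear of size $\nu^{-1/2}$.
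\end{abstract}

\section{Introduction}

\subsection{Geophysical fluids: a strongly stratified fluid above a wall}

In the half-space $\Omega=\R^2\times]0,\infty[$ we study
\begin{equation}
\begin{cases}
\pa_t U+u\cdot\n U-LU+\frac1\ee\cB U=-(\n p,0),\\
\dv u=0,\\
U_{|x_3=0}=0,\qquad U_{|t=0}=U_0.
\end{cases}
\tag{$S_{\ee,\nu}$}\label{S}
\end{equation}
Here $U=(u,\theta)=(u^h,u^3,\theta)$ gathers the velocity and the scaled density fluctuation, $\ee$ is the Froude number, and
$$
LU=(\nu\D u,\nu'\D\theta),\qquad \cB U=(0,0,\theta,-u^3).
$$
Throughout the article $A\geq1$ is fixed and $A^{-1}\nu\leq\nu'\leq A\nu$.

\begin{rem}
\sl In the whole space, the limit $\ee\to0$ is a flow that is two-dimensional in each horizontal plane. See \cite{Wid,Tak} for the inviscid system and \cite{Scr,Ch} for fixed viscosities. Horizontal walls are considered in \cite{DLS,KL} without viscosity, and in \cite{BBFOT} for a compressible model with fixed viscosity.
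\end{rem}

\subsection{The inviscid limit with a no-slip condition}

For the Navier--Stokes equations with Sobolev data, it is not known whether the inviscid limit holds near a no-slip wall; Kato \cite{Kato} gave an equivalent criterion. Prandtl's expansion has been justified for analytic data \cite{SC}, for vorticity supported away from the wall \cite{Mae}, and for Gevrey perturbations of concave layers \cite{GMM}. For Sobolev perturbations it is false in general \cite{Gre,GN}, and the Prandtl equation is ill-posed \cite{GD}.

Some physical effects restore the expansion. A tangential magnetic field does so for short times \cite{LXY}. For rotating fluids the standard regime is $\nu\sim\ee$, where $\ee$ is now the Rossby number. With isotropic viscosity one then needs a smallness or spectral assumption on the Ekman layer \cite{GM,Mas,Rou,CDGG}, and this layer can be unstable otherwise \cite{DG}.

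We address the corresponding question for stratification, for which we know of no earlier result. We show that in the regime $\nu\sim\ee$ the expansion holds with no stability assumption.

\subsection{Notations}

We write $x=(x_h,x_3)$, $\la z\ra=(1+z^2)^{1/2}$, and $\|\cdot\|$ for the norm of $L^2(\Omega)$. The horizontal and vertical variables are measured separately:
$$
|g|_n=\|g(\cdot,x_3)\|_{H^n(\R^2)},\qquad \|g\|_{(n)}^2=\sum_{|\alpha|\leq n}\|\pa_h^\alpha g\|^2 .
$$
Thus $|g|_n$ is a function of the vertical variable. We will often use that $H^n(\R^2)$ is an algebra contained in $L^\infty$ for $n\geq2$, and that
\begin{equation}
\sup_{x_3}|g|_n^2\leq C\|g\|_{(n)}\|\pa_3g\|_{(n)}.
\label{Sob}
\end{equation}
A four-component field is called divergence-free if its first three components are.

\subsection{The stratified/oscillating structure}

Let $\cQ=\n_h^\perp\D_h^{-1}\operatorname{curl}_h$ be the horizontal Leray projector, and set
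$$
\lambda(\xi)=\frac{|\xi_h|}{|\xi|},\qquad \mathsf p(\xi)=\Big(-\frac{\xi_3\,\xi_h}{|\xi||\xi_h|},\frac{|\xi_h|}{|\xi|}\Big).
$$
For $f\in L^2(\R^3;\mathbb C)$, odd in $x_3$, we define the wave
$$
\cW_f(\tau)=\big(\mathsf p(D)\operatorname{Re}f_\tau,\ \operatorname{Im}f_\tau\big),\qquad f_\tau=e^{i\tau\lambda(D)}f .
$$
The vector $\mathsf p$ is real, even, of length one and orthogonal to $\xi$, and the projection of $e_3$ on $\xi^\perp$ is $\lambda\mathsf p$. Hence $\cW_f$ is divergence-free, $\|\cW_f\|=\|f\|$, and $\pa_\tau\cW_f+\cB\cW_f=-(\n q,0)$ for some $q$. Its last two components are odd in $x_3$.

By reflection, every divergence-free $U_0\in L^2(\Omega)$ tangent to the wall is the sum of a \emph{stratified part} $(\cQ u_0^h,0,0)$ and an \emph{oscillating part} $\cW_f(0)$. The data are ill-prepared when the latter is not small.

\begin{defi}
\sl We call $f$ regular if it is odd in $x_3$ and $\hat f\in C_c^\infty(\{\xi_h\neq0,\ \xi_3\neq0\})$. For such $f$ and $Y\geq0$ we set
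\begin{equation}
\Sigma_f(\tau,x_h,Y)=\operatorname{Re}\int_{\R^3}e^{ix_h\cdot\xi_h+i\tau\lambda-Y\sqrt{i\lambda}}\ \frac{\mathsf p^h(\xi)\hat f(\xi)}{\sqrt{i\lambda}}\,\frac{d\xi}{(2\pi)^3},
\label{Sigma}
\end{equation}
where $\operatorname{Re}\sqrt{i\lambda}>0$.
\end{defi}
Regular functions are dense among odd functions of $L^2$. We have $\pa_\tau\Sigma_f=\pa_Y^2\Sigma_f$ and $\pa_Y\Sigma_{f|Y=0}=-\cW^h_{f|x_3=0}$. So $\pa_Y\Sigma_f$ is the Stokes layer that brings the wave to rest on the wall. In the original variables its thickness is
$$
\delta=\sqrt{\ee\nu}.
$$

\subsection{The limit system}

Set $\cN(v,w)=\cQ(v\cdot\n_hw)$. Away from the wall, the limit flow $v^E$ solves the two-dimensional Euler equations in each horizontal plane:
\begin{equation}
\pa_tv^E+\cN(v^E,v^E)=0,\qquad \dv_hv^E=0.
\label{Euler}
\end{equation}
Let $\bar v=v^E_{|x_3=0}$. In the variable $y=x_3/\sqrt\nu$, the layer $V=\bar v+v^B(t,x_h,y)$ solves
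\begin{equation}
\begin{cases}
\pa_tV+\cN(V,V)=\pa_y^2V,\qquad \dv_hV=0,\\
V_{|y=0}=0,\qquad V\to\bar v\quad\mbox{as }y\to\infty .
\end{cases}
\label{Layer}
\end{equation}
Unlike Prandtl's system, \eqref{Layer} has no normal velocity, and its pressure depends on $y$.

We call $(v_0^E,v_0^B)$ \emph{admissible} if both are horizontally divergence-free Schwartz functions of the vertical variable in $[0,\infty[$, with values in $H^n(\R^2;\R^2)$ for every $n$, and if $v_0^E+v_0^B=0$ on the wall.

\begin{prop}
\sl For admissible data, \eqref{Euler} and \eqref{Layer} have a unique global solution such that, for all $n$ and $T$, on $[0,T]$,
\begin{align*}
\sum_{i\leq1,\ j\leq2}|\pa_t^i\pa_3^jv^E|_n&\leq C_{n,T}\la x_3\ra^{-2},\\
|\pa_tv^B|_n+\sum_{j\leq2}|\pa_y^jv^B|_n&\leq C_{n,T}\la y\ra^{-2}.
\end{align*}
\label{PropLim}
\end{prop}

\subsection{Existence and convergence results for the strong solutions}

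For admissible data, a regular $f$ and an amplitude $M\geq1$, we set
$$
v(t,x)=v^E(t,x)+v^B\Big(t,x_h,\frac{x_3}{\sqrt\nu}\Big),
$$
$$
\Uapp=(v,0,0)+M\cW_f\Big(\frac t\ee\Big)+M\Big(\pa_Y\Sigma_f\big(\frac t\ee,x_h,\frac{x_3}\delta\big),0,0\Big).
$$

\begin{thm}[Boundary layer expansion]
\sl Let $A\geq1$ and $T>0$, let $(v_0^E,v_0^B)$ be admissible and let $f$ be regular. There exist $\nu_0,C>0$ with the following property. Assume that
\begin{equation}
0<\nu\leq\nu_0,\qquad M\geq1,\qquad M^2\ee\leq A\nu,\qquad M^4\nu\leq A,
\label{Regime}
\end{equation}
and that $U_0\in H_0^1(\Omega)$ is divergence-free with $\|U_0-\Uapp(0)\|_{(3)}\leq A\nu^{3/4}$. Then \eqref{S} has a unique strong solution on $[0,T]$, and
\begin{equation}
\sup_{[0,T]}\|U-\Uapp\|_{(3)}^2+\nu\int_0^T\|\n(U-\Uapp)\|_{(3)}^2\,dt\leq C\nu^{3/2}.
\label{Main}
\end{equation}
Moreover,
\begin{equation}
\|U-\Uapp\|_{L^4_TL^\infty}+\|U-(v,0,0)\|_{L^2_TL^\infty}\leq C\nu^{1/2}.
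\label{MainInf}
\end{equation}
\label{Th1}
\end{thm}

\begin{rem}
\sl
\begin{enumerate}
\item For $M=1$ the only relation between the parameters is $\ee\leq A\nu$. For $\ee=\nu^{3/2}$ the waves may have size $M=\ee^{-1/6}$.
\item The layer $v^B$ has amplitude one and $L^2$ norm of order $\nu^{1/4}$, so the error is much smaller than the layer. Its Reynolds number $\nu^{-1/2}$ goes to infinity. Its profile may have inflection points and reversed flow.
\item Such data exist: one example is the field $U^a(0)$ of Section \ref{SecApp}.
\end{enumerate}
\end{rem}

\subsection{Convergence results for the weak solutions}

A Leray solution of \eqref{S} is a weak solution in $C_w(\R_+;L^2)\cap L^2_{loc}(\R_+;H^1_0)$ that satisfies the energy inequality. As $\cB$ is bounded and skew-symmetric, the usual construction provides one for every divergence-free $U_0\in L^2$ tangent to the wall. The next result makes no assumption on the initial layers.

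\begin{thm}[Inviscid limit]
\sl Let $v_0\in L^2(\Omega;\R^2)$ satisfy $\dv_hv_0=0$ and $|v_0|_3\in L^\infty(\R_+)$, and let $v^E$ solve \eqref{Euler} with datum $v_0$. Let $f\in L^2$ be odd in $x_3$. Consider any family of Leray solutions $U$ of \eqref{S} such that
$$
\nu\to0,\qquad \ee\,\nu^{-7/4}\to0,\qquad U_0\to(v_0,0,0)+\cW_f(0)\ \mbox{ in }L^2 .
$$
Then, for every $T>0$,
$$
\sup_{t\leq T}\big\|U(t)-(v^E(t),0,0)-\cW_f(t/\ee)\big\|^2+\nu\int_0^T\|\n U\|^2dt\longrightarrow0 .
$$
\label{Th2}
\end{thm}

\begin{rem}
\sl
\begin{enumerate}
\item The flow $v^E$ may slip on the wall, and it may contain horizontal vortex sheets. These are the cases of interest: if $v_0$ is smooth and vanishes on the wall, so does $v^E$, and it can be used directly in an energy estimate.
\item We prove nothing for $\ee\gg\nu$. The Richardson number of the layer is $\nu/\ee^2$, which suggests stability for all $\ee\ll\nu^{1/2}$ (compare \cite{BBLC}). That range remains open, as does the unstratified problem.
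\end{enumerate}
\end{rem}

\subsection{Results for the classical Boussinesq system}

The pair $(u,\rho)$ with $\rho=-x_3/\ee^2+\theta/\ee$ solves
$$
\pa_tu+u\cdot\n u-\nu\D u+\rho e_3=-\n P,\qquad \pa_t\rho+u\cdot\n\rho=\nu'\D\rho,\qquad \dv u=0,
$$
with $u=0$ and $\rho=0$ on the wall. Both theorems are therefore statements about this system. They hold when the product of the Reynolds and Froude numbers is bounded (Theorem \ref{Th1}), or when $Re^{7/4}Fr\to0$ (Theorem \ref{Th2}).

\subsection{Method and plan}

We split off the waves as in Charve \cite{Ch}, which treats a background depending on $x_3$ in the whole space at fixed viscosity. There, one subtracts the limit flow and a wave that also absorbs the vertical pressure gradient of this flow. The wave is estimated in anisotropic norms, by freezing $\xi_h$ and using its vertical propagation, and a bootstrap controls the remainder.

Here an integration by parts, also at frozen $\xi_h$, shows that the waves leave the wall in a time of order $\ee$, and it controls their Stokes layer. Oscillating layers of this type are classical for rotating fluids \cite{Mas,CDGG}. The vertical pressure gradient is absorbed by a hydrostatic corrector.

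The main argument concerns one term: the product of the vertical velocity of the remainder with the vertical gradient of the background. In \cite{Ch} it is handled by Gronwall's lemma, which would now cost $e^{Ct/\sqrt\nu}$. We show that it is, up to harmless terms, the time derivative of a small quadratic form. This form is a version of the pseudomomentum of internal waves \cite{EP,AM}. Using a transported quantity to remove the normal velocity is also the idea of \cite{LXY}.

Section \ref{Sec2} proves Theorem \ref{Th1} and Section \ref{Sec3} proves Theorem \ref{Th2}. The appendix contains the proof of Proposition \ref{PropLim}, the dispersive estimates and the local theory.

\section{Existence and convergence of strong solutions: proof of Theorem \ref{Th1}}
\label{Sec2}

We assume \eqref{Regime} with $\nu_0\leq1/A$, so that $\ee\leq1$ and $M\delta\leq\sqrt A\,\nu$. Constants depend on $A$, $T$, the admissible data and $f$, but not on $\ee$, $\nu$ or $M$. We write $\tau=t/\ee$ and
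$$
\varpi(t)=1+\ee^{-1}\la\tau\ra^{-3/2},\qquad\mbox{so that}\qquad \int_0^T\varpi\,dt\leq C,\qquad \ee\varpi\leq2 .
$$

\subsection{Reformulation of the system}
\label{SecApp}

The field $v$ vanishes on the wall. By Proposition \ref{PropLim}, for every $n$,
\begin{equation}
\begin{gathered}
|v|_n+|\pa_tv|_n+(x_3+\nu^{1/2})|\pa_3v|_n\leq C,\\
\|v\|_{(n)}+\nu^{1/4}\|\pa_3v\|_{(n)}+\nu^{3/4}\|\pa_3^2v\|_{(n)}\leq C.
\end{gathered}
\label{estv}
\end{equation}
We introduce its pressure and the hydrostatic corrector:
$$
\pi=-\sum_{i,j\leq2}\D_h^{-1}\pa_i\pa_j(v^iv^j),\qquad \Theta=-\ee\,\pa_3\pi .
$$
As $\pi$ is quadratic in $v$, the function $\Theta$ vanishes on the wall. From \eqref{estv},
\begin{equation}
|\Theta|_n\leq C\ee\nu^{-1/2},\qquad \|\Theta\|_{(n)}+\nu^{1/2}\|\n\Theta\|_{(n)}\leq C\ee\nu^{-1/4}.
\label{estTheta}
\end{equation}

Next we make the Stokes layer divergence-free. Let $\psi=\psi_1-\psi_2$, with
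$$
\psi_1=M\delta\,\Sigma_f(\tau,x_h,x_3/\delta),\qquad \psi_2=M\delta\,e^{-x_3^2}\,\Sigma_f(\tau,x_h,0),
$$
and set
$$
W^b=(\pa_3\psi,-\dv_h\psi,0),\qquad W=(w,W^4)=M\cW_f(\tau)+W^b .
$$
On the wall $\psi=0$ and $\pa_3\psi=-M\cW_f^h$. Hence $W$ is divergence-free and vanishes on the wall. Proposition \ref{PropDisp} gives, for all $\alpha$ and $n$,
\begin{equation}
\begin{gathered}
\|\pa_h^\alpha W\|_{L^\infty}\leq CM\la\tau\ra^{-3/2},\qquad \|\psi\|_{(n)}\leq CM\delta\la\tau\ra^{-2},\\
\|W\|_{(n)}+M\|\n\cW_f\|_{(n)}+\|x_3\pa_3W^b\|_{(n)}\leq CM,\\
\|W^b\|_{(n)}\leq CM\delta^{1/2}\la\tau\ra^{-2},\qquad \|\n W^b\|_{(n)}\leq CM\delta^{-1/2}\la\tau\ra^{-2}.
\end{gathered}
\label{estW}
\end{equation}

Our approximate solution is
$$
U^a=(u^a,\theta^a)=(v,0,\Theta)+W .
$$
It is divergence-free and belongs to $H^1_0$. We have $U^a-\Uapp=(-\pa_3\psi_2,-\dv_h\psi,\Theta)$. Since $M\delta\leq C\nu$ and $M\delta^{1/2}\leq C\nu^{3/8}$,
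\begin{equation}
\|U^a-\Uapp\|_{(3)}+\nu^{1/2}\|\n(U^a-\Uapp)\|_{(3)}\leq C\nu^{3/4}.
\label{aapp}
\end{equation}

\begin{prop}
\sl For some $p^a$,
$$
\pa_tU^a+u^a\cdot\n U^a-LU^a+\tfrac1\ee\cB U^a+(\n p^a,0)=F^a+\dv G^a,
$$
where $\|F^a\|_{(3)}\leq C\nu^{3/4}\varpi$ and $\|G^a\|_{(3)}\leq C\nu^{5/4}$ on $[0,T]$.
\label{PropRes}
\end{prop}
\textbf{Proof:} we take $p^a=\pi+Mq/\ee$, where $q$ is the pressure of $\cW_f$, and we list all the errors.

\emph{Terms involving only $(v,0,\Theta)$.} By \eqref{Euler} and \eqref{Layer}, the error in the horizontal equation is
$$
\cN(v^E-\bar v,v^B)+\cN(v^B,v^E-\bar v)-\nu\D_hv-\nu\pa_3^2v^E .
$$
As $|v^E-\bar v|_n\leq Cx_3$, the first two terms are bounded in $|\cdot|_3$ by $Cx_3\la x_3/\sqrt\nu\ra^{-2}$. This function has $L^2(\R_+)$ norm $C\nu^{3/4}$. The other two terms are $O(\nu)$. The vertical equation holds exactly, by the choice of $\Theta$.

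Let $\pi^E$ be the pressure of $v^E$. The error in the last equation is
$$
\big[v\cdot\n_h\Theta-\ee\,\pa_3\pa_t\pi^E\big]-\big[\ee\,\pa_3\pa_t(\pi-\pi^E)+\nu'\D\Theta\big].
$$
The first bracket is $O(\ee\nu^{-1/4})$, and we put it in $F^a$. The second one is a divergence, and it defines $G^a$. Since $|\pa_t(\pi-\pi^E)|_3\leq C\la x_3/\sqrt\nu\ra^{-2}$, \eqref{estTheta} gives $\|G^a\|_{(3)}\leq C\ee\nu^{1/4}\leq C\nu^{5/4}$.

\emph{Linear terms involving $W$.} The interior wave leaves only $-ML\cW_f$, which is $O(M\nu)=O(\nu^{3/4})$. As $\pa_t\psi_1=\nu\pa_3^2\psi_1$,
$$
(\pa_t-\nu\D)\psi=-\nu\D_h\psi_1-(\pa_t-\nu\D)\psi_2,\qquad \tfrac1\ee\cB W^b=(0,0,0,\tfrac1\ee\dv_h\psi).
$$
By Proposition \ref{PropDisp}, the error due to $W^b$ is at most $CM\nu+CM\delta\ee^{-1}\la\tau\ra^{-2}\leq C\nu^{3/4}\varpi$.

\emph{Quadratic terms involving $W$.} These are
$$
v\cdot\n_hW,\quad w\cdot\n(v,0,\Theta),\quad w^h\cdot\n_hW,\quad Mw^3\pa_3\cW_f,\quad w^3\pa_3W^b .
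$$
In the first four we bound the factor $\n_hW$ or $w$ in $L^\infty$, and the other factor in $L^2$. For the last one we use that $w^3$ vanishes on the wall, so that
$$
|\pa_h^\alpha w^3|\leq x_3\|\pa_h^\alpha\dv_hw^h\|_{L^\infty}.
$$
By \eqref{estv}--\eqref{estW}, the sum is at most $C(M\nu^{-1/4}+M^2)\la\tau\ra^{-3/2}$. As $M\leq M^2\leq A\nu/\ee$, this is bounded by $C\nu^{3/4}\varpi$. $\blacksquare$

\medskip
The remainder $R=(r,\vartheta)=U-U^a$ is divergence-free, vanishes on the wall and solves
\begin{equation}
\pa_tR+v\cdot\n_hR+\tfrac1\ee\cB R+(\n p,0)=LR-(r\cdot\n v,0,0)-r\cdot\n R-F^a+\dv G,
\label{eqR}
\end{equation}
with a new pressure $p$. Here $G=-G^a-w\otimes R-r\otimes\big(W+(0,0,0,\Theta)\big)$. For $0\leq m\leq3$,
\begin{equation}
\|G\|_{(m)}\leq C\big(\ee\nu^{-1/2}+M\la\tau\ra^{-3/2}\big)\|R\|_{(m)}+C\nu^{5/4}.
\label{estG}
\end{equation}

\subsection{Estimate of the vertical momentum flux}

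The dangerous term in the energy estimate for \eqref{eqR} is $\int\pa_3v\cdot r^h\,r^3\,dx$. To treat it we use a one-sided mollifier. Fix $j\in C_c^\infty(\R^2\times]0,1[)$ with integral one, and set
$$
J_\ell g(x)=\int j(z)\,g(x+\ell z)\,dz .
$$
This operator only uses values inside $\Omega$. It commutes with derivatives and is bounded on $L^2$. Moreover,
\begin{equation}
\begin{gathered}
\|g-J_\ell g\|\leq C\ell\|\n g\|,\qquad \|J_\ell\n g\|\leq C\ell^{-1}\|g\|,\\
\|J_\ell g\|\leq C\min\big(\ell^{-1/2}\|g\|_{L^1_{x_3}L^2_{x_h}},\ \ell^{-3/2}\|g\|_{L^1}\big).
\end{gathered}
\label{estJ}
\end{equation}

In the next statement $v$ and $R$ are general.

\begin{prop}
\sl Let $v$ be an $\R^2$-valued Lipschitz field on $[0,T]\times\overline\Omega$ with $\dv_hv=0$ and $v_{|x_3=0}=0$. Assume that, for some $a,b\geq1$,
$$
|v|+|\n_hv|\leq a,\qquad |\pa_3v|+|\pa_tv|\leq b .
$$
Let $R=(r,\vartheta)\in C_w([0,T];L^2)\cap L^2_TH^1$ be a divergence-free weak solution of
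$$
\pa_tR+v\cdot\n_hR+\tfrac1\ee\cB R+(\n p,0)=\Phi,
$$
with $J_\ell\Phi\in L^2_TH^1$. Then, for $t\leq T$, with a constant depending only on $a$,
\begin{multline*}
\Big|\int_0^t\!\!\int_\Omega\pa_3v\cdot r^h\,r^3\Big|\leq C_a\frac\ee\ell\sup_{[0,t]}\|R\|^2+C_a\int_0^t\Big(\|R\|^2+b\ell\|R\|\|\n R\|\Big)\\
+C_a\,\ee\int_0^t\big(\|J_\ell\Phi\|+b\|R\|\big)\big(\|\n R\|+b\|R\|\big).
\end{multline*}
\label{PropFlux}
\end{prop}
\textbf{Proof:} let $S=(s,\sigma)=J_\ell R$ and $D_t=\pa_t+v\cdot\n_h$. By \eqref{estJ},
\begin{equation}
\Big|\int\pa_3v\cdot(r^hr^3-s^hs^3)\Big|\leq Cb\ell\|R\|\|\n R\|.
\label{replace}
\end{equation}
The field $S$ is divergence-free. It solves $D_tS+\ee^{-1}\cB S+(\n J_\ell p,0)=H$, where
$$
H=J_\ell\Phi+\frac1\ell\int\n_hj(z)\cdot\big(v(x+\ell z)-v(x)\big)\,R(x+\ell z)\,dz .
$$
Hence $H\in L^2_TH^1$ and
\begin{equation}
\|H\|\leq\|J_\ell\Phi\|+C_ab\|R\| .
\label{estH}
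\end{equation}

Split $s^h=s_S+s_P$ with $s_S=\cQ s^h$, and let $\omega=\pa_3s^h-\n_hs^3$. The following quantities satisfy equations without pressure:
\begin{equation}
\begin{cases}
D_t\sigma=\ee^{-1}s^3+H^4,\\
D_t\pa_3\sigma=\ee^{-1}\pa_3s^3+\pa_3H^4+E_1,\\
D_t\omega=\ee^{-1}\n_h\sigma+\pa_3H^h-\n_hH^3+E_2,\\
D_ts_S=\cQ H^h+E_3 .
\end{cases}
\label{four}
\end{equation}
The terms $E_1$ and $E_2$ come from commuting one derivative with $v\cdot\n_h$, so $\|E_1\|+\|E_2\|\leq C_ab\|\n S\|$. The last one is $E_3=[v\cdot\n_h,\cQ]s^h$. By Calder\'on's theorem \cite{Cal}, this commutator is bounded on $L^2(\R^2)$ with norm at most $C\|\n_hv\|_{L^\infty}$. Thus $\|E_3\|\leq C_a\|S\|$.

By \eqref{four}, the four quantities belong to $H^1([0,T];L^2)$. We may therefore differentiate
$$
\Gamma(t)=\ee\int_\Omega v\cdot\big(\sigma\,\omega+s_S\,\pa_3\sigma\big)\,dx,
$$
which satisfies $|\Gamma|\leq C_a\ee\ell^{-1}\|R\|^2$. As $\dv_hv=0$, we can apply $D_t$ under the integral. We obtain $\Gamma'=\mathcal I+\ee\,\mathcal E$, where
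$$
\mathcal I=\int v\cdot\big(s^3\omega+\sigma\n_h\sigma+s_S\,\pa_3s^3\big)
$$
and
\begin{multline*}
\mathcal E=\int D_tv\cdot(\sigma\omega+s_S\pa_3\sigma)+\int v\cdot\big(H^4\omega+\sigma(\pa_3H^h-\n_hH^3+E_2)\big)\\
+\int v\cdot\big((\cQ H^h+E_3)\pa_3\sigma+s_S(\pa_3H^4+E_1)\big).
\end{multline*}
In $\mathcal E$ we integrate by parts the derivatives that fall on $H$. There is no boundary term, because $v$ vanishes on the wall. This gives
\begin{equation}
|\mathcal E|\leq C_a\big(\|H\|+b\|R\|\big)\big(\|\n R\|+b\|R\|\big).
\label{estE}
\end{equation}

It remains to compute $\mathcal I$. The terms $\sigma\n_h\sigma$ and $s^3\n_hs^3$ are horizontal gradients, so they do not contribute. Since $\pa_3s^3=-\dv_hs_P$,
$$
\mathcal I=\int v\cdot\pa_3(s^hs^3)+\int v\cdot s_P\,\dv_hs_P .
$$
The field $s_P$ is a horizontal gradient, so $s_P\dv_hs_P=\dv_h(s_P\otimes s_P)-\frac12\n_h|s_P|^2$. Using again $v_{|x_3=0}=0$, we arrive at
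$$
\int\pa_3v\cdot s^h\,s^3=-\Gamma'-\int\n_hv:s_P\otimes s_P+\ee\,\mathcal E .
$$
The second term on the right is at most $C_a\|R\|^2$. We integrate in time and use \eqref{replace}, \eqref{estH} and \eqref{estE}. $\blacksquare$

\subsection{A priori estimates}

Let $U$ be the strong solution given by Proposition \ref{PropLoc}, with lifespan $T^*$. For $m\in\{2,3\}$ we set
$$
e_m=\|R\|_{(m)},\qquad d_m=\nu^{1/2}\|\n R\|_{(m)},\qquad X_m(t)^2=\sup_{[0,t]}e_m^2+\int_0^td_m^2 .
$$
By \eqref{aapp}, $e_3(0)\leq C\nu^{3/4}$. Hence, for small $\nu$,
\begin{equation}
T_1=\sup\big\{t<\min(T,T^*)\ :\ e_3\leq\nu^{5/8}\mbox{ on }[0,t]\big\}
\label{T1}
\end{equation}
is positive. We work on $[0,T_1[$.

\subsubsection{The linear terms}

For $|\alpha|\leq m$, the field $R_\alpha=(r_\alpha,\vartheta_\alpha)=\pa_h^\alpha R$ solves
$$
\pa_tR_\alpha+v\cdot\n_hR_\alpha+\tfrac1\ee\cB R_\alpha+(\n p_\alpha,0)=\Phi_\alpha,
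$$
$$
\Phi_\alpha=LR_\alpha-(r_\alpha^3\pa_3v,0,0)+F_\alpha+\dv\pa_h^\alpha G-\pa_h^\alpha(r\cdot\n R).
$$
The term $F_\alpha$ gathers $\pa_h^\alpha F^a$, $[\pa_h^\alpha,v\cdot\n_h]R$, $\pa_h^\alpha(r^h\cdot\n_hv)$, and the products $\pa_h^\beta r^3\,\pa_h^{\alpha-\beta}\pa_3v$ with $|\beta|\leq m-1$. For these products we use that $x_3\pa_h^{\alpha-\beta}\pa_3v$ is bounded, together with Hardy's inequality:
$$
\|x_3^{-1}\pa_h^\beta r^3\|\leq2\|\pa_h^\beta\dv_hr^h\|\leq Ce_m .
$$
Thus $\|F_\alpha\|\leq Ce_m+C\nu^{3/4}\varpi$. With \eqref{estG}, $M^2/\nu\leq A/\ee$ and $\ee\varpi\leq2$, we deduce
\begin{equation}
\|F_\alpha\|e_m+\ee\|F_\alpha\|^2+\nu^{-1}\|G\|_{(m)}^2\leq C\varpi\,(e_m^2+\nu^{3/2}).
\label{estFG}
\end{equation}
The energy inequality for $R_\alpha$ reads
\begin{multline}
\frac12\frac d{dt}\|R_\alpha\|^2+\frac\nu A\|\n R_\alpha\|^2\leq-\int\pa_3v\cdot r_\alpha^h\,r_\alpha^3\\
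+\|F_\alpha\|e_m+\nu^{-1/2}\|G\|_{(m)}d_m+\|r\cdot\n R\|_{(m)}e_m .
\label{Energy}
\end{multline}

\subsubsection{The flux term}

We apply Proposition \ref{PropFlux} to $R_\alpha$ with $a=C$, $b=C\nu^{-1/2}$ and $\ell=K\nu$. The constant $K\geq1$ will be chosen below, and the constants $C$ do not depend on it.

Since $H^m(\R^2)$ is an algebra, $\|\pa_h^\alpha(r\cdot\n R)\|_{L^1_{x_3}L^2_{x_h}}\leq C\nu^{-1/2}e_md_m$. By \eqref{estJ},
\begin{multline*}
\|J_\ell\Phi_\alpha\|+b\|R_\alpha\|\\
\leq C\nu^{-1/2}\Big(\frac{d_m}K+e_m+\nu^{1/2}\|F_\alpha\|+\nu^{-1/2}\|G\|_{(m)}+\nu^{-1/2}e_md_m\Big).
\end{multline*}
The other factors in Proposition \ref{PropFlux} satisfy
$$
\ee\big(\|\n R_\alpha\|+b\|R_\alpha\|\big)\leq C\ee\nu^{-1/2}(d_m+e_m),
$$
$$
b\ell\|R_\alpha\|\|\n R_\alpha\|\leq CKe_md_m,\qquad \frac\ee\ell\leq\frac AK .
$$
We recall that $\ee/\nu\leq A$, and that $\nu^{-1/2}e_m\leq\nu^{1/8}$ by \eqref{T1}. Young's inequality and \eqref{estFG} then give
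$$
\Big|\int_0^t\!\!\int\pa_3v\cdot r_\alpha^h\,r_\alpha^3\Big|\leq C\Big(\frac1K+\nu^{1/8}\Big)X_m(t)^2+C_K\int_0^t\varpi\,(e_m^2+\nu^{3/2}).
$$
We insert this in \eqref{Energy}, use \eqref{estFG} once more, and sum over $\alpha$. Fixing $K$ large and then $\nu_0$ small, we obtain
\begin{equation}
X_m(t)^2\leq C\nu^{3/2}+C\int_0^t\varpi\,e_m^2+C\int_0^t\|r\cdot\n R\|_{(m)}\,e_m,\qquad m=2,3.
\label{Apriori}
\end{equation}

\subsection{Bootstrap and convergence}

We first take $m=2$. By \eqref{Sob} and $\pa_3r^3=-\dv_hr^h$,
$$
\sup_{x_3}|r^3|_2\leq Ce_3,\qquad \sup_{x_3}|r^h|_2\leq C(e_2+\nu^{-1/2}d_2).
$$
Also $\|\n_hR\|_{(2)}\leq Ce_3$ and $\|\pa_3R\|_{(2)}\leq\nu^{-1/2}d_2$. Therefore
$$
\|r\cdot\n R\|_{(2)}\,e_2\leq Ce_3(e_2+\nu^{-1/2}d_2)e_2\leq C\nu^{1/8}(e_2^2+d_2^2).
$$
For small $\nu$, \eqref{Apriori} and Gronwall's lemma yield
\begin{equation}
X_2(t)\leq C\nu^{3/4}.
\label{X2}
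\end{equation}

We now take $m=3$. The inequality $|gg'|_3\leq C(|g|_2|g'|_3+|g|_3|g'|_2)$ and \eqref{Sob} give
$$
\|r\cdot\n R\|_{(3)}\,e_3\leq C\nu^{-3/4}\Big(e_2^{1/2}d_2^{1/2}\,d_3\,e_3+d_2\,d_3^{1/2}e_3^{3/2}\Big).
$$
For any $\eta>0$, this is at most $\eta d_3^2+C_\eta\,\chi\,e_3^2$, where
$$
\chi=\nu^{-3/2}e_2d_2+\nu^{-1}d_2^{4/3}.
$$
By \eqref{X2} and H\"older's inequality, $\int_0^t\chi\leq C$. We fix $\eta$ small and apply Gronwall's lemma to \eqref{Apriori}. This gives $X_3(t)\leq C\nu^{3/4}$ for $t<T_1$.

For small $\nu$ this bound is less than $\frac12\nu^{5/8}$. By continuity, $T_1=\min(T,T^*)$. By \eqref{Sob},
$$
\|R\|_{L^4(0,T_1;L^\infty)}\leq C\nu^{-1/4}\sup_{t<T_1}X_2(t)\leq C\nu^{1/2}.
$$
As $U^a$ is bounded, the blow-up criterion of Proposition \ref{PropLoc} shows that $T^*>T$.

Estimate \eqref{Main} now follows from \eqref{aapp}. Together with \eqref{Sob}, it gives the first bound in \eqref{MainInf}. Finally, Proposition \ref{PropDisp} gives
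$$
\|\Uapp-(v,0,0)\|_{L^2_TL^\infty}\leq CM\ee^{1/2}\leq C\nu^{1/2},
$$
and Theorem \ref{Th1} is proved. $\blacksquare$

\section{Proof of Theorem \ref{Th2}}
\label{Sec3}

\subsection{Regularization of the limit}

We mollify $v_0$ and cut it off in $x_3$. This provides fields $v_{0,k}\to v_0$ in $L^2$, with vertical support compact in $]0,\infty[$, such that $(v_{0,k},0)$ is admissible and $\sup_{k,x_3}|v_{0,k}|_3<\infty$.

Let $v_k$ be the corresponding solutions of \eqref{Euler}. They vanish near the wall, so $v^B=0$. By the two-dimensional theory \cite{MB}, there is a number $a$, \emph{independent of $k$}, such that $|v_k|+|\n_hv_k|\leq a$ on $[0,T]\times\Omega$. An $L^2$ estimate in each plane then gives
$$
\sup_{[0,T]}\|v_k-v^E\|\leq e^{aT}\|v_{0,k}-v_0\| .
$$
We also choose regular functions $f_k\to f$ in $L^2$, and we set $\gamma_k=\|v_{0,k}-v_0\|+\|f_k-f\|$.

Fix $k$. Let $U^a$ be the field of Section \ref{SecApp} built from $(v_{0,k},0)$, $f_k$ and $M=1$. Condition \eqref{Regime} holds for small $\nu$. Below, $C_k$ and $o(1)$ may depend on $k$. By \eqref{estTheta} and \eqref{estW},
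\begin{equation}
\sup_{[0,T]}\|U^a-(v_k,0,0)-\cW_{f_k}(t/\ee)\|^2+\nu\int_0^T\|\n U^a\|^2=o(1).
\label{close}
\end{equation}
By the energy inequality, $R=U-U^a$ therefore satisfies
\begin{equation}
\|R\|_{L^\infty_TL^2}+\nu^{1/2}\|\n R\|_{L^2_TL^2}\leq C_k .
\label{crude}
\end{equation}
It solves \eqref{eqR} with $v=v_k$. Proposition \ref{PropRes}, \eqref{estG} and $\ee/\nu\to0$ give
\begin{equation}
\|F^a\|_{L^1_TL^2}+\ee^{1/2}\|F^a\|_{L^2_TL^2}+\nu^{-1/2}\|G\|_{L^2_TL^2}=o(1).
\label{small}
\end{equation}

\subsection{A priori estimates and convergence}

The field $U^a$ is smooth, divergence-free and zero on the wall, so it is an admissible test function. Combining the weak formulation with the energy inequality in the usual way, and using \eqref{crude} and \eqref{small}, we get
\begin{multline}
\|R(t)\|^2+\frac{2\nu}A\int_0^t\|\n R\|^2\\
\leq\|R(0)\|^2+2a\int_0^t\|R\|^2-2\int_0^t\!\!\int\pa_3v_k\cdot r^h\,r^3+o(1).
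\label{rel}
\end{multline}

We apply Proposition \ref{PropFlux} with $b=C_k$ and $\ell=\eta\nu^{1/2}$, for a fixed $\eta\in]0,1[$. Let $\Phi$ be the right-hand side of \eqref{eqR}. By \eqref{estJ} and \eqref{crude},
$$
\|J_\ell(r\cdot\n R)\|_{L^2_TL^2}\leq C\ell^{-3/2}\|R\|_{L^\infty_TL^2}\|\n R\|_{L^2_TL^2}\leq C_{k,\eta}\,\nu^{-5/4}.
$$
By \eqref{small}, the other terms of $J_\ell\Phi$ are bounded in $L^2_TL^2$ by $C_{k,\eta}\,\ee^{-1/2}$. Hence the last integral in Proposition \ref{PropFlux}, with its factor $\ee$, is at most
$$
C_{k,\eta}\,\ee\,\big(\nu^{-5/4}+\ee^{-1/2}\big)\nu^{-1/2}=C_{k,\eta}\big(\ee\nu^{-7/4}+(\ee/\nu)^{1/2}\big)\longrightarrow0 .
$$
Moreover $\ee/\ell\to0$, and $b\ell\int_0^T\|R\|\|\n R\|\leq C_k\eta$. Thus
$$
\Big|\int_0^t\!\!\int\pa_3v_k\cdot r^h\,r^3\Big|\leq C_a\int_0^t\|R\|^2+C_k\eta+o(1),
$$
where $C_a$ does not depend on $k$.

We insert this in \eqref{rel} and apply Gronwall's lemma. We let $\nu\to0$, and then $\eta\to0$. This gives
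$$
\limsup_{\nu\to0}\Big(\sup_{[0,T]}\|R\|^2+\nu\int_0^T\|\n R\|^2\Big)\leq C_{a,A,T}\,\gamma_k^2 .
$$
By \eqref{close} and $\|\cW_{f_k}-\cW_f\|=\|f_k-f\|$, the quantity in Theorem \ref{Th2} obeys a bound of the same form. It remains to let $k\to\infty$. $\blacksquare$

\section{Appendix}

\subsection{Study of the limit system: proof of Proposition \ref{PropLim}}

We use three classical inequalities for divergence-free fields on $\R^2$ \cite{MB}. For $n\geq3$,
\begin{gather}
|(\cN(V,V),V)_{H^n}|\leq C_n\|\n_hV\|_{L^\infty}|V|_n^2,\label{KP}\\
|(\cN(V,V')+\cN(V',V),V')_{H^n}|\leq C_n|V|_{n+1}|V'|_n^2,\label{KPlin}\\
\|\n_hV\|_{L^\infty}\leq C\big(1+|V|_0+\|\operatorname{curl}_hV\|_{L^\infty}\log(e+|V|_3)\big).\label{BKM}
\end{gather}

\emph{The outer flow.} In \eqref{Euler}, $x_3$ is a parameter. Global regularity for the two-dimensional Euler equations and \eqref{KP} give $|v^E|_n\leq C|v_0^E|_n$ on $[0,T]$. We differentiate in $x_3$ and use \eqref{KPlin} to obtain
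$$
|\pa_3v^E|_n\leq C|\pa_3v_0^E|_n,\qquad |\pa_3^2v^E|_n\leq C\big(|\pa_3^2v_0^E|_n+|\pa_3v_0^E|_{n+1}^2\big).
$$
The bounds on the time derivatives follow from the equation.

\emph{The layer.} We add $\iota\D_hV$ to the right-hand side of \eqref{Layer}, with $0<\iota\leq1$, and we omit the condition at infinity. We extend $V$ and $\cN(V,V)$ as odd functions of $y$. The horizontal heat flow gains one derivative. A fixed point argument therefore gives a local solution that is bounded and $C^1$ in $y$, with values in every $H^n$. It is classical for $t>0$, and it persists as long as $\sup_y|V|_3$ is finite. The following bounds are uniform in $\iota$.

The function $\operatorname{curl}_hV$ solves a transport-diffusion equation and vanishes at $y=0$. By the maximum principle it stays bounded by its initial supremum. Taking the scalar product with $V$ in the horizontal variables only, we get
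$$
(\pa_t-\pa_y^2)|V|_0^2\leq0,\qquad (\pa_t-\pa_y^2)|V|_n^2\leq C_n\|\n_hV\|_{L^\infty}|V|_n^2,
$$
with zero boundary values. So $|V|_0$ is bounded. By the maximum principle and \eqref{BKM}, the function $\Lambda(t)=\log(e+\sup_y|V|_3^2)$ satisfies $\Lambda(t)\leq C+C\int_0^t\Lambda$. The solution is thus global, and $\sup_y|V|_n\leq C_{n,T}$ for all $n$.

The equation gives $\pa_y^2V=0$ at $y=0$ for $t>0$. By \eqref{KPlin}, the even function $g=|\pa_yV|_n^2$ then satisfies $(\pa_t-\pa_y^2)g\leq Cg$ on the whole line. Hence
$$
g(t)\leq e^{Ct}e^{t\pa_y^2}g(0)\leq C\la y\ra^{-6}.
$$

If $V'$ is the difference of the solutions with parameters $\iota$ and $\iota'$, then
$$
(\pa_t-\pa_y^2)|V'|_0^2\leq C|V'|_0^2+C(\iota+\iota').
$$
The solutions therefore converge as $\iota\to0$, in $L^\infty_yH^n$ for all $n$ by interpolation. The same inequality gives uniqueness.

The odd extensions of $V_{|t=0}$ and of $\cN(V,V)$ are $C^1$ in $y$, because both vanish at $y=0$. So the limit satisfies
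$$
\pa_y^2V(t)=e^{t\pa_y^2}\pa_y^2V(0)-\int_0^t\pa_ye^{(t-t')\pa_y^2}\,\pa_y\cN(V,V)(t')\,dt' .
$$
As $|\pa_y\cN(V,V)|_n\leq C\la y\ra^{-3}$, we get $|\pa_y^2V|_n\leq C\la y\ra^{-3}$.

Finally, the bound on $\pa_yV$ shows that $V$ has a limit $V_\infty$ as $y\to\infty$, with $|V-V_\infty|_n\leq C\la y\ra^{-2}$. This limit solves the two-dimensional Euler equations with datum $v_0^E(\cdot,0)$, so $V_\infty=\bar v$. The bound on $\pa_tv^B$ follows from
$$
\pa_tv^B=\pa_y^2V-\cN(V,V)+\cN(\bar v,\bar v).\qquad\blacksquare
$$

\subsection{Isotropic and anisotropic dispersive estimates}

\begin{prop}
\sl Let $f$ be regular. There is $c>0$ such that, for all integers $n,i,j\geq0$,
\begin{gather}
\|\cW_f(\tau)\|_{H^n}+\la\tau\ra^{3/2}\|\cW_f(\tau)\|_{W^{n,\infty}}\leq C,\label{iso}\\
\|\pa_\tau^i\pa_Y^j\Sigma_f(\tau,\cdot,Y)\|_{H^n(\R^2)}\leq C\la\tau\ra^{-2}e^{-cY}.\label{aniso}
\end{gather}
\label{PropDisp}
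\end{prop}
\textbf{Proof:} the $H^n$ bound follows from Plancherel's theorem. At $\xi=(|\xi_h|,0,\xi_3)$ the Hessian of $\lambda$ is block diagonal. Its entry in the direction $e_2$ is $\xi_3^2/(|\xi_h||\xi|^3)$, and the remaining block has determinant $-\xi_3^2/|\xi|^6$. By rotation invariance,
$$
\det\n^2\lambda=-\frac{\xi_3^4}{|\xi_h||\xi|^9},
$$
which does not vanish on the support of $\hat f$. The stationary phase estimate \cite[Ch.~VIII]{St} gives \eqref{iso}.

For \eqref{aniso} we freeze $\xi_h$, as in \cite{Ch}, and consider the integral in $\xi_3$ in \eqref{Sigma}. On the support of $\hat f$, the vertical group velocity $\pa_{\xi_3}\lambda=-|\xi_h|\xi_3/|\xi|^3$ is bounded away from zero. Moreover $\operatorname{Re}\sqrt{i\lambda}\geq2c$ there, for some $c>0$. Derivatives in $\tau$ and $Y$ only multiply the amplitude by smooth functions of $\xi$. Two integrations by parts in $\xi_3$ thus bound the integral by $C\la\tau\ra^{-2}\la Y\ra^2e^{-2cY}$, uniformly in $\xi_h$. Since $\xi_h$ stays in a compact set, Plancherel's theorem in $x_h$ gives the result. $\blacksquare$

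\subsection{Local strong solutions}

\begin{prop}
\sl Fix $\ee,\nu,\nu'>0$, and let $U_0\in H^1_0(\Omega)$ be divergence-free. Then \eqref{S} has a unique maximal solution $U\in C([0,T^*[;H^1_0)\cap L^2_{loc}([0,T^*[;H^2)$. If $T^*<\infty$, then $\int_0^{T^*}\|u\|_{L^\infty}^2dt=\infty$. If $\|U_0\|_{(3)}<\infty$, then $U$ is continuous in time for $\|\cdot\|_{(3)}$, and $\|\n U\|_{(3)}\in L^2_{loc}([0,T^*[)$.
\label{PropLoc}
\end{prop}
\textbf{Proof:} for fixed $\ee$ the term $\ee^{-1}\cB U$ is a bounded linear perturbation. Existence and uniqueness are therefore obtained as for the Navier--Stokes equations \cite{Sohr}. Testing with the Stokes operator applied to $u$, and with $-\D\theta$, gives
$$
\frac d{dt}\|\n U\|^2\leq C\big(\|u\|_{L^\infty}^2\|\n U\|^2+\|U\|^2\big),
$$
where $C$ now depends on $\ee$, $\nu$ and $\nu'$. This proves the blow-up criterion.

Horizontal derivatives preserve the boundary condition and commute with $\cB$. Moreover $\|u\otimes U\|_{(3)}\leq C\|U\|_{L^\infty}\|U\|_{(3)}$. Using horizontal difference quotients, one order at a time, we obtain
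$$
\frac d{dt}\|U\|_{(3)}^2+\frac\nu A\|\n U\|_{(3)}^2\leq C\big(1+\|U\|_{L^\infty}^2\big)\|U\|_{(3)}^2 .
$$
As $H^2\subset L^\infty$, Gronwall's lemma gives the bounds in the last statement. The equation then yields the continuity in time. $\blacksquare$

\end{document}
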